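\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\cur}[1]{[\![#1]\!]}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}

\title{Metric currents that are not flat chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given integers $2\le k\le n-1$, we construct a compactly supported metric $k$--current of finite mass in $\R^n$ which is not a flat chain. The flat chain conjecture of Ambrosio and Kirchheim is thus false outside the known cases $k=1$ and $k=n$. The support of the current is negligible for every flat $k$--chain of finite mass, and it can have Hausdorff dimension $k$. The proof is a nested construction that loosely resembles the gliding hump behind the nonlinear uniform boundedness principle for Sobolev maps.
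\end{abstract}

\maketitle

\section{Introduction}

When $1\le k\le n$, a \emph{metric $k$--current} in $\R^n$, in the sense of Ambrosio and Kirchheim \cite{AK}, is a multilinear functional $T(f,\pi)=T(f,\pi_1,\dotsc,\pi_k)$ of a bounded Lipschitz function $f$ and of $k$ Lipschitz functions $\pi_i$ on $\R^n$, with the following properties:
\begin{enumerate}
\item[(a)] (continuity) $T(f,\pi^l)\to T(f,\pi)$ if $\pi^l\to\pi$ pointwise with bounded Lipschitz constants;
\item[(b)] (locality) $T(f,\pi)=0$ if some $\pi_i$ is constant on a neighbourhood of $\{f\ne0\}$;
\item[(c)] (finite mass) there is a finite Borel measure $\mu$ such that
\[
 |T(f,\pi)|\le \prod_{i=1}^k\Lip(\pi_i)\int_{\R^n}|f|\,d\mu .
\]
\end{enumerate}
The support and the mass $\M(T)$ of $T$ are the support and the total mass of the least such measure. A compactly supported metric current induces a classical current of finite mass,
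\[
 \widetilde T\Bigl(\sum_{I}\omega_I\,dx_{i_1}\wedge\dotsb\wedge dx_{i_k}\Bigr)
 =\sum_I T(\omega_I,x_{i_1},\dotsc,x_{i_k}).
\]

A compactly supported classical current $N$ is \emph{normal} when $N$ and $\partial N$ have finite mass. The \emph{flat chains of finite mass} of Federer and Fleming are the limits in mass of normal currents supported in a common compact set \cite[4.1.17]{Federer}. We write $\|N\|$ for the mass measure of a classical current $N$.

\subsection{The flat chain conjecture}
Ambrosio and Kirchheim proved that every flat chain of finite mass comes from a metric current. They conjectured that, conversely, $\widetilde T$ is always a flat chain \cite[Section 11]{AK}.

This was proved for $k=1$ by Schioppa \cite{Schioppa} (see also \cite{MarcheseMerlo}) and for $k=n$ by De Philippis and Rindler \cite{DPR}. For intermediate dimensions, the question has been related to the closability of Jacobians with respect to singular measures \cite{ABM} and to Lusin type solvability theorems \cite{DM1,DM2}. The closest earlier work is that of Tak\'a\v{c} \cite{Takac}, who disproved the analogous conjecture for the currents of Lang \cite{Lang}, on which no finite mass condition is imposed. His result includes the case $k=n\ge 2$, in which the original conjecture is true, and he records the original conjecture as open. To our knowledge no case with $2\le k\le n-1$ had been decided. We decide all of them.

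\begin{theorem}\label{thmMain}
If $2\le k\le n-1$, then there exists a compactly supported metric $k$--current $T$ in $\R^n$ such that $\widetilde T$ is not a flat chain.
\end{theorem}

For $1\le k\le n$, the flat chain conjecture therefore holds if and only if $k=1$ or $k=n$.

\subsection{Size of the counterexamples}
We call a compact set $E\subset\R^n$ \emph{$k$--negligible} if $\|N\|(E)=0$ for every flat $k$--chain $N$ of finite mass. Such a set is in particular purely $k$--unrectifiable. A \emph{gauge} is a continuous increasing function $\gamma$ on $[0,+\infty)$ with $\gamma(0)=0$, and $\Haus^\gamma$ is the associated Hausdorff measure. Theorem~\ref{thmMain} follows at once from the next statement.

\begin{theorem}\label{thmSize}
Let $2\le k\le n-1$ and let $\gamma$ be a gauge such that $\gamma(r)/r^k\to0$ as $r\to0$. There exist a $k$--negligible compact set $E\subset\R^n$ with $\Haus^\gamma(E)=0$ and a metric $k$--current $T$ supported in $E$ such that $\widetilde T\ne0$.
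\end{theorem}

The condition on the gauge is optimal, because no counterexample is concentrated on a set of $\sigma$--finite $\Haus^k$ measure (Proposition~\ref{propLimit}). If $\gamma(r)=r^k/\log(1/r)$ for small $r$, then $E$ has Hausdorff dimension exactly $k$.

By Schioppa's theorem, the contraction of $\widetilde T$ with any constant $(k-1)$--form is a flat $1$--chain. Theorem~\ref{thmSize} thus also shows that the one-dimensional structure of a measure, which is described by its decomposability bundle \cite{AM}, can provide $k$ independent directions while the measure is singular with respect to every normal $k$--current. A related example, of a measure in $\R^3$ with a two-dimensional bundle which is not a superposition of rectifiable surfaces, has been attributed to A.~M\'ath\'e; we have not seen that construction.

\subsection{Density of the counterexamples}
Let $\K$ be the set of pairs $(f,\pi)$ such that $|f|\le1$, $\Lip(f)\le1$ and $\Lip(\pi_i)\le1$ for each $i$, and define
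\[
 \|T\|_*=\sup\,\{|T(f,\pi)| : (f,\pi)\in\K\}.
\]
In this norm, counterexamples approximate every polyhedral chain with almost no increase of mass.

\begin{theorem}\label{thmDense}
Let $2\le k\le n-1$, let $P$ be a real polyhedral $k$--chain in $\R^n$ and let $\varepsilon>0$. There exists a metric $k$--current $T$, supported in a $k$--negligible compact set, such that
\[
 \|T-P\|_*\le\varepsilon\qquad\text{and}\qquad \M(T)\le\M(P)+\varepsilon .
\]
\end{theorem}

\subsection{A nested gliding hump}
Our construction loosely resembles the proof of the nonlinear uniform boundedness principle of Monteil and Van Schaftingen \cite{MVS}. When one energy is not controlled by another, they open maps so as to create regions where they are constant, fill such regions with clusters of small copies of a bad configuration, and patch a sequence of clusters so that one energy has a finite sum and the other does not.

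Here the two quantities are the norm $\|\cdot\|_*$ and the flat norm. Placing clusters side by side as in \cite{MVS} cannot succeed, since a series of flat chains with summable masses is a flat chain. We place instead each generation \emph{inside} the previous one, so that all generations use the same mass. We work in $\R^{k+1}$ with coordinates $(t,y)\in\R\times\R^k$, and with diffuse families of hyperplanes parallel to the $t$--axis. The $j$th generation is produced by three operations.
\begin{description}
\item[Twisting] The hyperplanes are turned by an angle $\pm\varepsilon_j$, whose sign alternates rapidly with $t$.
\item[Opening] Thin gaps are opened around the changes of sign, so that the direction is locally constant on what remains.
\item[Clustering] The mass is gathered into many thin layers parallel to the new hyperplanes.
\end{description}
The effects of the twists on $\|\cdot\|_*$ add up like $(\sum\varepsilon_j^2)^{1/2}$, whereas the obstruction to flatness adds up like $\sum\varepsilon_j$. We take $\varepsilon_j$ proportional to $1/j$.

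Two other known ideas enter the proof. The first is that an oscillation of a Jacobian forces extra stretching along lines, of which a Lipschitz map can afford only a bounded amount. It is due to Burago and Kleiner \cite{BK} and McMullen \cite{McMullen}, and it was brought to metric currents by Tak\'a\v{c} \cite{Takac}. The second is the Venetian blind construction (see \cite{Falconer}), of which the sections $\{t=\text{constant}\}$ of our set are instances. We detect it by functions similar to the width functions of Alberti, Cs\"ornyei and Preiss \cite{ACP}.

\subsection{Structure of the article}
Section~\ref{secTools} contains the estimates for a single twisting and a single clustering. They are iterated in Section~\ref{secConstruction}, where the three theorems are proved. Section~\ref{secLimit} treats sets of $\sigma$--finite $\Haus^k$ measure.

\section{Toolbox}\label{secTools}

We fix $k\ge2$ and write the points of $\R^{k+1}$ as $x=(t,y)$. A vector is \emph{horizontal} if its $t$--component vanishes. We identify horizontal vectors with vectors of $\R^k$, whose canonical basis is $e_1,\dotsc,e_k$. Integrals are taken over $\R^{k+1}$ with respect to Lebesgue measure unless otherwise indicated.

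\subsection{Integration by parts in determinants}
We use the weak continuity of determinants in the following classical form.

\begin{lemma}\label{lemDet}
Let $\varphi\in BV(\R^d)$ have compact support and let $U$ be a bounded neighbourhood of this support. If $g,u_2,\dotsc,u_d$ are Lipschitz functions on $\R^d$, then
\begin{equation}\label{eqParts}
 \Bigl|\int_{\R^d}\varphi\det(\nabla g,\nabla u_2,\dotsc,\nabla u_d)\Bigr|
 \le |D\varphi|(\R^d)\,\sup_U|g|\,\prod_{i=2}^d\Lip(u_i).
\end{equation}
If $u,v:\R^d\to\R^d$ have $L$--Lipschitz components, then
\begin{equation}\label{eqDiff}
 \Bigl|\int_{\R^d}\varphi\,(\det Du-\det Dv)\Bigr|
 \le d\,L^{d-1}\,|D\varphi|(\R^d)\,\max_i\sup_U|u_i-v_i|.
\end{equation}
\end{lemma}

\begin{proof}
For smooth functions, the integral in \eqref{eqParts} equals
\[
 -\int_{\R^d} g\det(\nabla\varphi,\nabla u_2,\dotsc,\nabla u_d)
\]
by Stokes' theorem, and Hadamard's inequality gives the estimate. The general case follows by mollification. To obtain \eqref{eqDiff}, we replace the components of $u$ by those of $v$ one at a time.
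\end{proof}

For a compactly supported vector field $F\in L^1(\R^{k+1},\R^{k+1})$ we set
\[
 \cur{F}(f,\pi)=\int f\det(\nabla\pi_1,\dotsc,\nabla\pi_k,F).
\]
This is a metric $k$--current. Indeed, locality is clear, and (c) holds with $\mu=|F|\,dx$ by Hadamard's inequality. Continuity follows from \eqref{eqDiff} when $fF$ is smooth, and in general by approximating $fF$ in $L^1$.

\subsection{Interpolation in the first variable}
A number is \emph{dyadic} if it equals $2^{-i}$ for some integer $i\ge0$. Given a dyadic $h$, the \emph{$h$--intervals} are the intervals $I=[ih,(i+1)h)$ with $i\in\Z$, and the \emph{$h$--slabs} are the sets $I\times\R^k$.

An \emph{$h$--weight} is a compactly supported function $w\ge0$ which, on each $h$--slab, is a smooth function of $y$ alone. An \emph{$h$--direction} is a field of horizontal unit vectors which is constant on each $h$--slab. Both properties persist when $h$ is replaced by a smaller dyadic number.

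Given $(f,\pi)\in\K$, let $\pi^h$ be the map that agrees with $\pi$ on $h\Z\times\R^k$ and is affine in $t$ in between. Each of its components satisfies
\begin{equation}\label{eqInterp}
 |\pi_i^h-\pi_i|\le h,\qquad |\partial_t\pi_i^h|\le1,\qquad
 |\nabla_y\pi_i^h|\le1,\qquad |\nabla_y\partial_t\pi_i^h|\le 2/h .
\end{equation}
If $h'\le h$ is dyadic, then for every $y$ the value of $\partial_t\pi^h$ on an $h$--interval is the average of $\partial_t\pi^{h'}$ over that interval. Hence, for every $h$--weight $w$,
\begin{equation}\label{eqPyth}
 \int w\,|\partial_t\pi^{h'}-\partial_t\pi^h|^2
 =\int w\,|\partial_t\pi^{h'}|^2-\int w\,|\partial_t\pi^h|^2 .
\end{equation}

\subsection{Twisting}
We write $r_\ell(t)=(-1)^{\lfloor t/\ell\rfloor}$. The next lemma says that a Lipschitz map can detect a rapidly alternating twist only through the oscillation of its derivative in $t$.

\begin{lemma}[Twisting]\label{lemTwist}
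Let $w$ be an $h$--weight, let $\tau$ be an $h$--direction and let $\eta>0$. There exist dyadic numbers $h_*\le\ell<h$ such that, for every dyadic $h'\le h_*$ and every $(f,\pi)\in\K$,
\[
 \bigl|\cur{r_\ell w\tau}(f,\pi)\bigr|
 \le\sqrt k\int w\,|\partial_t\pi^{h'}-\partial_t\pi^h|+\eta .
\]
\end{lemma}

\begin{proof}
Let $h'\le\ell<h$ be dyadic and set $\sigma=\pi^{h'}$. On each of the finitely many $\ell$--slabs $S$ that meet $\supp w$, the field $\tau$ is equal to a constant vector $\tau_S$. We apply \eqref{eqDiff} in $\R^{k+1}$ to the function $\varphi=1_Sfw$ and to the maps $(\pi,\tau_S\cdot x)$ and $(\sigma,\tau_S\cdot x)$. By \eqref{eqInterp} we get
\begin{equation}\label{eqTw1}
 \bigl|\cur{r_\ell w\tau}(f,\pi)-\cur{r_\ell w\tau}(f,\sigma)\bigr|\le C_1h',
\end{equation}
where $C_1$ depends only on $k$, $w$ and $\ell$.

Since $\tau$ is horizontal, expansion along the row of $t$--components gives
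\[
 \det(\nabla\sigma_1,\dotsc,\nabla\sigma_k,\tau)=\partial_t\sigma\cdot M .
\]
Here, for fixed $t$, the component $M_i$ is up to sign the Jacobian determinant of the map of $y\in\R^k$ whose components are the functions $\sigma_m(t,y)$ with $m\ne i$ and $\tau\cdot y$. In particular $|M|\le\sqrt k$. It follows that
\begin{equation}\label{eqTw2}
 \bigl|\cur{r_\ell w\tau}(f,\sigma)\bigr|
 \le\sqrt k\int w\,|\partial_t\sigma-\partial_t\pi^h|
 +\Bigl|\int_\R r_\ell(t)\,\Phi(t)\,dt\Bigr|,
\end{equation}
where
\[
 \Phi(t)=\int_{\R^k}\bigl(f\,w\;\partial_t\pi^h\cdot M\bigr)(t,y)\,dy .
\]

Let $t$ and $t'$ lie in the same $h$--interval. Between $t$ and $t'$, the functions $w$, $\tau$ and $\partial_t\pi^h$ do not change, while $f$ and each $\sigma_m$ change by at most $|t-t'|$. We apply \eqref{eqDiff} in $\R^k$ with $\varphi=(fw\,\partial_t\pi_i^h)(t,\cdot)$, whose gradient is controlled by \eqref{eqInterp}. This yields
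\[
 |\Phi(t)-\Phi(t')|\le C_2|t-t'|,
\]
where $C_2$ depends only on $k$, $w$ and $h$. Each $h$--interval splits into pairs of consecutive $\ell$--intervals, on which $r_\ell$ has opposite signs. The last term in \eqref{eqTw2} is therefore at most $C_3\ell$, where $C_3$ again depends only on $k$, $w$ and $h$.

We choose first $\ell$ so that $C_3\ell\le\eta/2$, and then $h_*$ so that $C_1h_*\le\eta/2$.
\end{proof}

\subsection{Clustering}
Gathering the mass into layers parallel to the current has a small effect, which does not depend on how thin the layers are.

\begin{lemma}[Clustering]\label{lemCluster}
Let $w$ be an $h$--weight and let $\nu$ be an $h$--direction. There is a constant $C(w,h)$ with the following property. If $b\ge0$ is smooth and $1$--periodic with mean $1$, and if $\lambda>0$, then $\hat w(x)=w(x)\,b(\lambda\nu\cdot x)$ is an $h$--weight,
\[
 \|\cur{(\hat w-w)\nu}\|_*\le\frac{C(w,h)}{\lambda},
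\]
and, for every bounded Borel function $\varphi$ that is Lipschitz in $y$,
\[
 \Bigl|\int\varphi\,(\hat w-w)\Bigr|
 \le\frac{C(w,h)}{\lambda}\bigl(\|\varphi\|_\infty+\|\nabla_y\varphi\|_\infty\bigr).
\]
\end{lemma}

\begin{proof}
On an $h$--slab $S$ the field $\nu$ is a constant horizontal vector $\nu_S$, so $\hat w$ is an $h$--weight. The function $B(s)=\int_0^s(b-1)$ satisfies $|B|\le1$. If $g(x)=\lambda^{-1}B(\lambda\nu_S\cdot x)$, then $|g|\le1/\lambda$ and $(\hat w-w)\nu=w\nabla g$ on $S$. The first estimate follows from \eqref{eqParts}, applied with $1_Sfw$ in the role of $\varphi$ and summed over the slabs that meet $\supp w$. For the second, we write $\hat w-w=w\,\nu_S\cdot\nabla_yg$ on $S$ and integrate by parts in $y$.
\end{proof}

\section{Construction of the counterexamples}\label{secConstruction}

\subsection{A single obstruction in codimension one}
All three theorems will be deduced from the following statement.

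\begin{proposition}\label{propMain}
Let $k\ge2$ and let $\gamma$ be a gauge with $\gamma(r)/r^k\to0$ as $r\to0$. Let $w_0$ be a $1$--weight with $\int w_0=1$, and let $\delta\le1/4$ be dyadic. There exist a compact set $E\subset\R^{k+1}$, a Borel function $\chi:\R^{k+1}\to[0,1]$ equal to $1$ on $E$, and a metric $k$--current $T$ supported in $E$, such that:
\begin{enumerate}
\item[(i)] $\Haus^\gamma(E)=0$;
\item[(ii)] $\|T-\cur{w_0e_1}\|_*\le C\delta$ and $\M(T)\le1+C\delta$, where $C$ depends only on $k$;
\item[(iii)] for each $\omega\in\{dy_1\wedge dt,\ dy_2\wedge dt,\ dy_1\wedge dy_2\}$ there are smooth $1$--forms $\alpha_l$ such that $\alpha_l\to0$ uniformly, the forms $d\alpha_l$ are uniformly bounded, and $d\alpha_l\to\chi\omega$ at every point.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof $C$ denotes constants that depend only on $k$. For $j\ge1$ we set
\[
 \varepsilon_j=\delta/j,\qquad\eta_j=2^{-j}\delta .
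\]
We construct by induction a dyadic number $h_j$, an $h_j$--weight $w_j$, a function $\theta_j(t)$ which is constant on $h_j$--intervals, and a function $\chi_j\in C_c^\infty(\R^{k+1},[0,1])$ equal to $1$ on $\supp w_j$. The angle $\theta_j$ defines the $h_j$--directions
\[
 \nu_j=\cos\theta_j\,e_1+\sin\theta_j\,e_2,\qquad
 \tau_j=-\sin\theta_j\,e_1+\cos\theta_j\,e_2 .
\]
We start from $h_0=1$, $\theta_0=0$, the given $w_0$ and any admissible $\chi_0$. Steps 1--3 lead from $j-1$ to $j$.

\medbreak
\noindent\emph{Step 1: Twisting.}
We apply Lemma~\ref{lemTwist} to $w_{j-1}$, $\tau_{j-1}$ and $\eta_j$. It gives dyadic numbers $\ell_j<h_{j-1}$ and $h_j\le\eta_j\ell_j$ such that, for every $(f,\pi)\in\K$,
\begin{equation}\label{eqStepTwist}
 \bigl|\cur{r_{\ell_j}w_{j-1}\tau_{j-1}}(f,\pi)\bigr|
 \le\sqrt k\int w_{j-1}|\partial_t\pi^{h_j}-\partial_t\pi^{h_{j-1}}|+\eta_j .
\end{equation}
We set $\theta_j=\theta_{j-1}+\varepsilon_jr_{\ell_j}$. This function is constant on $\ell_j$--intervals, and
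\begin{equation}\label{eqRot}
 \nu_j=\cos\varepsilon_j\,\nu_{j-1}+\sin\varepsilon_j\,r_{\ell_j}\tau_{j-1}.
\end{equation}

\medbreak
\noindent\emph{Step 2: Opening.}
The set
\[
 A_j=\bigcup_{i\in\Z}\bigl[(i+\eta_j)\ell_j,(i+1-\eta_j)\ell_j\bigr)
\]
is a union of $h_j$--intervals. Thus $w_j'=1_{A_j}(t)\,w_{j-1}$ is an $h_j$--weight, and
\begin{equation}\label{eqLoss}
 \int|w_j'-w_{j-1}|=2\eta_j\int w_{j-1}.
\end{equation}
We choose a smooth function $a_j:\R\to[0,1]$ which equals $1$ on $A_j$ and vanishes near $\ell_j\Z$, and we set $\psi_j=a_j(t)\,\chi_{j-1}$.

\medbreak
\noindent\emph{Step 3: Clustering.}
With the constant of Lemma~\ref{lemCluster}, we choose $\lambda_j$ so large that
\begin{equation}\label{eqLambda}
 C(w_j',h_j)/\lambda_j\le\eta_jh_j
 \qquad\text{and}\qquad
 \lambda_j\ge2^j\bigl(1+\|\nabla\psi_j\|_\infty\bigr).
\end{equation}
For $0<\rho\le1/4$, consider the bounded set
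\[
 \{x\in\supp\chi_0 : \operatorname{dist}(\lambda_j\nu_j\cdot x,\Z)\le\rho\}.
\]
It lies within distance $\rho$ of a finite family of hyperplanes that does not depend on $\rho$. It is therefore covered by at most $K_j\rho^{-k}$ sets of diameter at most $\rho$, with $K_j$ independent of $\rho$. We fix $\rho_j\le1/(4j)$ such that
\begin{equation}\label{eqCover}
 K_j\rho_j^{-k}\gamma(\rho_j)\le1/j .
\end{equation}

We take smooth $1$--periodic functions $\beta_j:\R\to[0,1]$ and $b_j\ge0$ such that $\beta_j$ is supported within distance $\rho_j$ of $\Z$, $\beta_j=1$ on $\supp b_j$, and $b_j$ has mean $1$. We define
\[
 w_j=w_j'\,b_j(\lambda_j\nu_j\cdot x),\qquad
 \chi_j=\psi_j\,\beta_j(\lambda_j\nu_j\cdot x).
\]
The function $\chi_j$ is smooth because $\psi_j$ vanishes near the jumps of $\nu_j$, and it equals $1$ on $\supp w_j$. This completes the induction.

Since $\chi_j\le\psi_j\le\chi_{j-1}$, we can set
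\[
 \chi=\lim_{j\to\infty}\chi_j,\qquad E=\bigcap_{j\ge0}\{\chi_j=1\}.
\]
The set $E$ is compact, and (i) follows from \eqref{eqCover}.

By Lemma~\ref{lemCluster} and \eqref{eqLambda}, we have $\int w_j\le\int w_{j-1}+\eta_j$, so that $\int w_j\le1+\delta\le 2$ for every $j$. The same lemma and \eqref{eqLoss} then give
\begin{gather}
 \|\cur{(w_j-w_{j-1})\nu_j}\|_*\le5\eta_j,\label{eqErr1}\\
 \Bigl|\int\varphi\,(w_j-w_{j-1})\Bigr|
 \le5\eta_j\bigl(\|\varphi\|_\infty+h_j\|\nabla_y\varphi\|_\infty\bigr).\label{eqErr2}
\end{gather}

\medbreak
\noindent\emph{Step 4: Square summability of the oscillations.}
We fix $(f,\pi)\in\K$ and set
\[
 I_j=\int w_j|\partial_t\pi^{h_j}|^2,\qquad
 D_j=\Bigl(\int w_{j-1}|\partial_t\pi^{h_j}-\partial_t\pi^{h_{j-1}}|^2\Bigr)^{1/2}.
\]
By \eqref{eqInterp}, the function $\varphi=|\partial_t\pi^{h_j}|^2$ satisfies $\|\varphi\|_\infty\le k$ and $h_j\|\nabla_y\varphi\|_\infty\le4k$. Hence \eqref{eqPyth} and \eqref{eqErr2} imply
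\[
 D_j^2=\int w_{j-1}|\partial_t\pi^{h_j}|^2-I_{j-1}\le I_j-I_{j-1}+25k\eta_j .
\]
Since $0\le I_j\le2k$, summation gives
\begin{equation}\label{eqSquare}
 \sum_{j\ge1}D_j^2\le C .
\end{equation}

\medbreak
\noindent\emph{Step 5: The metric current.}
Let $c_0=1$ and $c_j=c_{j-1}/\cos\varepsilon_j$. This sequence increases to a limit $c\le1+C\delta^2$. We define
\[
 T_j=c_j\cur{w_j\nu_j},
\]
so that $T_0=\cur{w_0e_1}$. By \eqref{eqRot},
\[
 T_j-T_{j-1}=c_j\sin\varepsilon_j\,\cur{r_{\ell_j}w_{j-1}\tau_{j-1}}
 +c_j\cur{(w_j-w_{j-1})\nu_j}.
\]
From \eqref{eqStepTwist}, \eqref{eqErr1} and the Cauchy--Schwarz inequality we obtain
\[
 |(T_j-T_{j-1})(f,\pi)|\le C(\varepsilon_jD_j+\eta_j).
\]
We sum over $j$, use \eqref{eqSquare}, and only then take the supremum over $\K$. For $l>j\ge 0$ this gives
\begin{equation}\label{eqCauchy}
 \|T_l-T_j\|_*\le C\Bigl(\sum_{i>j}\varepsilon_i^2\Bigr)^{1/2}+C\sum_{i>j}\eta_i .
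\end{equation}

By homogeneity, the limit $T(f,\pi)=\lim_{j}T_j(f,\pi)$ exists for every bounded Lipschitz $f$ and every Lipschitz $\pi$. It is multilinear and local. For fixed $f$ the convergence is uniform over all $\pi$ with a given bound on the Lipschitz constants, so $T$ inherits the continuity (a) from the currents $T_j$.

Let $\mu$ be the weak limit of a subsequence of the measures $w_j\,dx$. Its total mass is at most $1+\delta$. It is supported in $E$, because $\supp w_l\subset\{\chi_j=1\}$ when $l\ge j$. Passing to the limit in Hadamard's inequality, we get
\[
 |T(f,\pi)|\le c\prod_{i=1}^k\Lip(\pi_i)\int|f|\,d\mu .
\]
Thus $T$ is a metric current supported in $E$, with $\M(T)\le c(1+\delta)$. Together with \eqref{eqCauchy} for $j=0$, this proves (ii).

\medbreak
\noindent\emph{Step 6: The test forms.}
Let $m_j\le1/2$ be the mean of $\beta_j$. We define
\[
 B_j(s)=\int_0^s\frac{\beta_j-m_j}{1-m_j},\qquad
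 G_j=\lambda_j^{-1}\psi_j\,B_j(\lambda_j\nu_j\cdot x).
\]
Then $|B_j|\le1$, the function $G_j$ is smooth, and
\[
 |B_j'-\beta_j|=\frac{m_j}{1-m_j}(1-\beta_j)\le1-\beta_j .
\]
By \eqref{eqLambda} and since $\psi_j\le\chi_{j-1}$, it follows that
\begin{equation}\label{eqG}
 |G_j|\le2^{-j},\qquad|\nabla G_j-\chi_j\nu_j|\le\chi_{j-1}-\chi_j+2^{-j}.
\end{equation}

For $\omega=dy_1\wedge dy_2$, we take $\alpha_l=G_l\,(\tau_l\cdot dy)$. As $G_l$ vanishes near the jumps of $\tau_l$, this form is smooth and $d\alpha_l=dG_l\wedge(\tau_l\cdot dy)$. We have $(\nu_l\cdot dy)\wedge(\tau_l\cdot dy)=dy_1\wedge dy_2$, and $\chi_{l-1}-\chi_l\to0$ at every point. The required properties thus follow from \eqref{eqG}.

For $\omega=dy_i\wedge dt$ with $i\in\{1,2\}$, we use the divergence of $\sum\varepsilon_j$. The unit vectors $\nu_{j-1}$ and $\nu_j$ lie in the plane spanned by $e_1$ and $e_2$, and they make an angle $\varepsilon_j$. By Cramer's rule,
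\[
 \sin\varepsilon_j\,e_i=p_j\nu_{j-1}+q_j\nu_j,
\]
where $p_j(t)$ and $q_j(t)$ are constant on $\ell_j$--intervals and $|p_j|,|q_j|\le1$. For $j\ge2$, the function
\[
 H_j=a_jp_jG_{j-1}+q_jG_j
\]
is smooth, because $a_j$ and $G_j$ vanish near $\ell_j\Z\times\R^k$. The coefficients depend only on $t$, so
\begin{multline*}
 \nabla_yH_j-\sin\varepsilon_j\,\chi_je_i
 =a_jp_j(\nabla_yG_{j-1}-\chi_{j-1}\nu_{j-1})\\
 +p_j(\psi_j-\chi_j)\nu_{j-1}+q_j(\nabla_yG_j-\chi_j\nu_j).
\end{multline*}
By \eqref{eqG}, the norm of the right-hand side is at most $2(\chi_{j-2}-\chi_j)+3\cdot2^{-j}$. The sum telescopes, and therefore at every point
\begin{equation}\label{eqH}
 \sum_{j\ge2}|H_j|\le2,\qquad
 \sum_{j\ge2}|\nabla_yH_j-\sin\varepsilon_j\,\chi_je_i|\le6 .
\end{equation}
We set
\[
 s_l=\sum_{j=2}^l\sin\varepsilon_j,\qquad
 u_l=\frac1{s_l}\sum_{j=2}^lH_j,\qquad \alpha_l=u_l\,dt .
\]
Since $s_l\to+\infty$ and $\chi_j\to\chi$, we deduce from \eqref{eqH} that $u_l\to0$ uniformly, that $\nabla_yu_l$ is uniformly bounded, and that $\nabla_yu_l\to\chi e_i$ at every point. As $d\alpha_l=(\nabla_yu_l\cdot dy)\wedge dt$, this proves (iii).
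\end{proof}

The derivative $\partial_tu_l$ is not controlled in Step 6, and it does not appear in $d\alpha_l$. This is why the functions $u_l$ can be used to test flat chains, although the continuity axiom (a) says nothing about them.

\subsection{Negligibility in every codimension}

\begin{lemma}\label{lemNegl}
Let $n\ge k+1$ and let $E$ be given by Proposition~\ref{propMain}. Then $E\times\{0\}$ is $k$--negligible in $\R^n=\R^{k+1}\times\R^{n-k-1}$.
\end{lemma}

\begin{proof}
The equality $\|N\|(E\times\{0\})=0$ passes to limits in mass, so we may assume that $N$ is normal. We write $N=\xi\|N\|$, where $\xi$ is a field of unit $k$--vectors, and we denote the coordinates of $\R^n$ by $(t,y,z)$.

Let $\omega$ and $\alpha_l$ be as in (iii), extended independently of $z$. For every smooth $(k-2)$--form $\zeta$,
\[
 N(d\alpha_l\wedge\zeta)=\partial N(\alpha_l\wedge\zeta)+N(\alpha_l\wedge d\zeta)\longrightarrow0 .
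\]
By dominated convergence, $\int_{\R^n}\chi\,\langle\xi,\omega\wedge\zeta\rangle\,d\|N\|=0$. Since $\zeta$ is arbitrary, every coordinate of $\xi$ that involves at least two of the variables $t,y_1,y_2$ vanishes $\|N\|$--almost everywhere on $E\times\{0\}$.

We repeat the argument with the functions $l^{-1}\arctan(lz_i)$ in place of $\alpha_l$ and with $(k-1)$--forms $\zeta$. The differentials of these functions are bounded and converge pointwise to $1_{\{z_i=0\}}dz_i$. Hence every coordinate of $\xi$ that involves some $z_i$ also vanishes almost everywhere on $E\times\{0\}$.

A coordinate that involves no $z_i$ omits exactly one of the $k+1$ variables $t,y_1,\dotsc,y_k$, so it involves at least two of $t,y_1,y_2$. Thus $\xi=0$ almost everywhere on $E\times\{0\}$, which means that this set is $\|N\|$--null.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmSize} and \ref{thmMain}]
We apply Proposition~\ref{propMain} with any admissible $w_0$ and with $\delta$ so small that $C\delta<1$. Since
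\[
 |\cur{w_0e_1}(1,t,y_2,\dotsc,y_k)|=1,
\]
we have $T(1,t,y_2,\dotsc,y_k)\ne0$ by (ii). We regard $T$ as a metric current in $\R^n$ by restricting its arguments to $\R^{k+1}\times\{0\}$. Then $\widetilde T\ne0$, and Theorem~\ref{thmSize} follows from (i) and Lemma~\ref{lemNegl}.

The current $\widetilde T$ has finite mass and is supported in a $k$--negligible set. If it were a flat chain it would vanish. This proves Theorem~\ref{thmMain}.
\end{proof}

\subsection{Patching rescaled copies}

\begin{proof}[Proof of Theorem \ref{thmDense}]
Up to an error which is arbitrarily small in mass, and hence in $\|\cdot\|_*$, the chain $P$ is a finite sum of real multiples of oriented $k$--cubes whose masses add up to at most $\M(P)$. A similarity of $\R^n$ multiplies all masses by the same factor, changes $\|\cdot\|_*$ by a bounded factor and preserves $k$--negligible sets. Finite unions of such sets are $k$--negligible. It is thus enough to treat the cube
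\[
 Q=[0,1]\times\{0\}\times[0,1]^{k-1}\subset\R^{k+1}.
\]

Let $w_0$ be the $1$--weight obtained by convolving the measure $\Haus^k|_Q$ in the variable $y$ with a nonnegative mollifier of radius $r$. For a suitable orientation of $Q$, the current $\cur{w_0e_1}$ is an average of translates of $Q$ by vectors of length at most $r$. By \eqref{eqDiff}, applied in the hyperplane that contains $Q$ with $\varphi=1_Qf$, each of these translates is within $Cr$ of $Q$ in the norm $\|\cdot\|_*$. Proposition~\ref{propMain} and Lemma~\ref{lemNegl} now give a metric current $T$, supported in a $k$--negligible compact set, such that
\[
 \|T-Q\|_*\le C(r+\delta),\qquad\M(T)\le1+C\delta .
\]
We conclude by taking $r$ and $\delta$ small.
\end{proof}

\section{The limiting case $\gamma(r)=r^k$}\label{secLimit}

We show that Theorem~\ref{thmSize} does not extend to the gauge $r^k$. The argument combines known results in a standard way.

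\begin{proposition}\label{propLimit}
If a compactly supported metric $k$--current $T$ in $\R^n$ is concentrated on a Borel set of $\sigma$--finite $\Haus^k$ measure, then $\widetilde T$ is a flat chain.
\end{proposition}

\begin{proof}
We write $\widetilde T=\xi\|\widetilde T\|$ and recall the following facts from \cite[Sections 2 and 3]{AK}. The functional $T(f,\pi)$ extends to bounded Borel functions $f$, and it vanishes if some $\pi_i$ is constant on $\{f\ne0\}$. When $\pi$ is also of class $C^1$,
\[
 T(f,\pi)=\int_{\R^n} f\,\langle\xi,d\pi_1\wedge\dotsb\wedge d\pi_k\rangle\,d\|\widetilde T\| .
\]
Restrictions of $T$ to Borel sets, and their images under Lipschitz maps, are metric currents.

Let $K$ be a compact purely $k$--unrectifiable set with $\Haus^k(K)<+\infty$; this includes the case $\Haus^k(K)=0$. By the Besicovitch--Federer projection theorem \cite[Section 3.3]{Federer}, the set $p(K)$ is Lebesgue null for almost every orthogonal projection $p:\R^n\to\R^k$. The mass measure of a metric $k$--current in $\R^k$ is absolutely continuous \cite[Theorem 1.15]{DPR}. Hence, for such a projection and for every Borel set $B\subset K$, the image under $p$ of the restriction of $T$ to $B$ vanishes, and so $T(1_B,p)=0$. Thus $\langle\xi,dp_1\wedge\dotsb\wedge dp_k\rangle=0$ almost everywhere on $K$. Finitely many of these covectors span the space of $k$--covectors, and therefore $\|\widetilde T\|(K)=0$.

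We decompose the set that carries $T$ into its rectifiable and purely unrectifiable parts. By inner regularity, $\|\widetilde T\|$ is absolutely continuous with respect to $\Haus^k$ and is concentrated on countably many $k$--dimensional submanifolds of class $C^1$. Locality, applied to local defining functions of these submanifolds, shows that $\xi$ is tangent to them almost everywhere. So $\widetilde T$ is a sum, convergent in mass, of oriented pieces of $C^1$ submanifolds with integrable multiplicities. Each piece is a limit in mass of normal currents, and hence $\widetilde T$ is a flat chain.
\end{proof}

\end{document}
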